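# Spinor norms on cohomology and Saito's conjecture over number fields

Claude

*Autonomous unpublished manuscript*

## Introduction

**0.1.** Let $K$ be a field of characteristic $0$ with absolute Galois group $G_K$. Put $H^i(K)=H^i(G_K,\mathbf Z/2)$, and let $(a)\in H^1(K)$ be the class of $a\in K^*$. We identify $H^2(K)$ with the $2$-torsion of $\mathrm{Br}(K)$. For a prime $\ell$, let $\chi_\ell$ be the cyclotomic character. Let $c_\ell\in H^2(K)$ be the class of the quaternion algebra over $\mathbf Q$ ramified exactly at $\ell$ and $\infty$; thus $c_2=(-1)(-1)$.

A quadratic space $\langle a_1,\dots,a_N\rangle$ over $K$ has a Hasse–Witt class $hw=\prod_i(1+(a_i))$. An orthogonal $\ell$-adic representation of $G_K$ has a Stiefel–Whitney class $sw$ (see 1.2). We keep only the terms of degree $\le2$. Both classes are multiplicative, so they are defined for virtual objects.

Let $X$ be a smooth proper $K$-scheme of pure even dimension $n=2m$. Put $H^q_\ell=H^q(X_{\bar K},\mathbf Q_\ell)(m)$ and $H^q_{dR}=H^q_{dR}(X/K)$. On $H^n_\ell$ and $H^n_{dR}$ we take the cup product form multiplied by $(-1)^m$. Writing $\mathrm{Hyp}(U)$ for the hyperbolic space $U\oplus U^\vee$, we set
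$$[X]_\ell=H^n_\ell+\sum_{q<n}(-1)^q\mathrm{Hyp}(H^q_\ell),\qquad [X]_{dR}=H^n_{dR}+\sum_{q<n}(-1)^q\mathrm{Hyp}(H^q_{dR}).$$
Let $e_q$ be the Euler characteristic of the sheaf $\Omega^q_X$, and let $\eta=\sum_{q<m}(-1)^q(m-q)e_q$. Define
$$\delta_\ell(X)=sw_2([X]_\ell)+hw_2([X]_{dR})+(2)\,hw_1([X]_{dR})+\eta\,(c_\ell+c_2)\ \in H^2(K).$$
T. Saito [Sa] conjectured that $\delta_\ell(X)=0$. (He allows any field of characteristic $\ne2,\ell$, and he expands the identity in terms of $H^n$.) We prove the conjecture over number fields and their completions.

**Theorem 0.2.** *If $K$ is a number field, a finite extension of $\mathbf Q_p$, or $\mathbf R$, then $\delta_\ell(X)=0$ for all $X$ and all $\ell$.*

The main step is the following formula for the spinor norm $\theta$ (see 1.1). Let $w=sw_1([X]_\ell):G_K\to\mathbf Z/2$, so that $(-1)^w=\det H^n_\ell$.

**Theorem 0.3.** *For any $K$ of characteristic $0$ and any $\ell$, we have $\theta([X]_\ell)=2^w\chi_\ell^{\,\eta}$ as homomorphisms $G_K\to\mathbf Q_\ell^*/\mathbf Q_\ell^{*2}$.*

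**0.4.** For $n=0$ the conjecture is Serre's formula for the trace form [Se1]. That formula was extended by Fröhlich [F] and, over more general bases, in [EKV] and [CCMT]. Saito proved his conjecture in the following cases:

- $K$ is $p$-adic, $p\ne2,\ell$, and $X$ has a regular projective model whose special fibre has at most ordinary double points;
- $K$ is unramified over $\mathbf Q_p$, $p=\ell>n+1$, and $X$ has good reduction;
- $K=\mathbf R$ and $X$ is projective;
- $K$ contains $\bar{\mathbf Q}$;
- $X$ is a hypersurface and $\ell>n+1$.

We know of no earlier proof for arbitrary $X$ over a $p$-adic field or a number field. In Sec. 5 we also obtain the conjecture for complete intersections over any field of characteristic $0$. We do not prove it for arbitrary $X$ over other fields, and we do not treat positive characteristic.

The closest result to 0.3 is that of Elsenhans and Jahnel [EJ] on the square class of $\det(1+\mathrm{Frob})$. This gives the spinor norm of a Frobenius element which does not have the eigenvalue $-1$. The link between spinor norms and values of $L$-functions is also used in [Zy] and [AV].

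Our method shares its use of the Hasse principle with Lusztig's proof of the rationality of unipotent representations [L]. There an invariant over $\mathbf Q$ is found place by place: $\ell$-adic cohomology gives the places $\ell\ne p$, duality gives the real place, and the Hasse principle disposes of the place $p$. We argue place by place first for the square class of a spinor norm (see 2.5), where this leaves one undetermined exponent. We then do so for a Brauer class (see 4.1), which fixes that exponent. The first step requires the eigenvalue $-1$ to be absent. We arrange this by moving to a family of double covers, a geometric form of the families of quadratic twists in [Ka].

## 1. Orthogonal representations

**1.1.** Let $V$ be a quadratic space over a field $k$ of characteristic $0$, with form $\langle\,,\rangle$. Let $\langle t\rangle V$ be $V$ with its form multiplied by $t$. Let $s_v$ be the reflection in a non-isotropic vector $v$. The spinor norm $\theta:O(V)(k)\to k^*/k^{*2}$ sends $s_v$ to $\langle v,v\rangle$.

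Let $\tilde O(V)$ be the double cover of the algebraic group $O(V)$ whose $\bar k$-points are the products of vectors of norm $1$ in the Clifford algebra, with $v$ lying over $s_v$. The preimage of $SO(V)$ is $\mathrm{Spin}(V)$. We use the following facts ([F], [Se1]; for (b) see [Z]).

(a) $G_k$ acts on a lift of $g\in O(V)(k)$ to $\tilde O(V)(\bar k)$ by the same signs as on $\sqrt{\theta(g)}$.

(b) If $-1$ is not an eigenvalue of $g$, then $\theta(g)=\det((1+g)/2)$.

(c) If $\det g=(-1)^w$, the spinor norm of $g$ on $\langle t\rangle V$ is $t^w\theta(g)$.

(d) Let $V'$ be the twist of $V$ by a cocycle $c:G_k\to O(V)(\bar k)$. Let $\partial c\in H^2(k)$ be the obstruction to lifting $c$ to $\tilde O(V)$. Then $hw(V')=hw(V)(1+\det c+\partial c)$.

**1.2.** Let $\Gamma$ be a profinite group or a local Weil group, and let $k$ be $\mathbf Q_\ell$ or $\bar{\mathbf Q}_\ell$. Representations are continuous and finite dimensional over $k$. For an orthogonal representation $V$, let $sw_1(V)\in H^1(\Gamma,\mathbf Z/2)$ be its determinant. Let $sw_2(V)\in H^2(\Gamma,\mathbf Z/2)$ be the class of the pullback of the extension $\tilde O(V)(\bar k)$.

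Let $R(\Gamma)$ be the Grothendieck group of representations. Let $RO(\Gamma)$ be the group generated by the orthogonal representations, with additivity for orthogonal sums and with the relations $V=U^\perp/U+\mathrm{Hyp}(U)$ for $\Gamma$-stable totally isotropic $U\subset V$. The cokernel of $\mathrm{Hyp}:R(\Gamma)\to RO(\Gamma)$ is the Witt group.

On the stabilizer of $U$, the double cover is pulled back from the Levi quotient. Hence $sw$ and $\theta$ are defined on $RO(\Gamma)$. We have $\theta(\mathrm{Hyp}\,U)=\det U$. The class $sw_2(\mathrm{Hyp}\,U)$ is the obstruction to finding a $\bar k^*$-valued character whose square is $\det U$.

**Lemma 1.3.** *An element of $RO(\Gamma)$ is determined by its Witt class together with its image in $R(\Gamma)$. If $k=\bar{\mathbf Q}_\ell$, it is determined by its image in $R(\Gamma)$.*

Suppose that both invariants of $x$ vanish. Then $x=\mathrm{Hyp}(u)$ with $u+u^\vee=0$. Duality permutes the irreducible representations, so $u=v-v^\vee$ for some $v$, and $x=0$.

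If $k=\bar{\mathbf Q}_\ell$, then $RO(\Gamma)$ is generated by the irreducible orthogonal representations, each having a unique form up to isometry, and by the $\mathrm{Hyp}(U)$ with $U$ irreducible, not orthogonal, and taken up to duality. Their images in $R(\Gamma)$ are linearly independent. ∎

**Lemma 1.4.** *Let $L$ be a unimodular $\mathbf Z_\ell$-lattice and let $g\in O(L)$ have determinant $(-1)^w$.*

*(a) If $\ell\ne2$, then $\theta(g)$ has even valuation.*

*(b) Let $\ell=2$. Assume that $g$ fixes a vector $u\in L$ with $\langle x,x\rangle\equiv\langle x,u\rangle \pmod 2$ for all $x\in L$. Then the valuation of $\theta(g)$ is congruent to $w$ modulo $2$.*

Assume first that $\ell\ne2$ or that $L$ is even. Then $\langle x,x\rangle/2$ is a nonsingular quadratic form over $\mathbf Z_\ell$, and $g$ is induced by a homogeneous unit of its Clifford algebra [Kn, Ch. IV]. So the spinor norm for this form is a unit, and we conclude by 1.1(c).

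In the general case of (b), add to $L$ a positive number of copies of $\langle1\rangle$ on which $g$ acts trivially, and add their generators to $u$. We can thus assume that $L$ is odd, $u\notin2L$ and $\langle u,u\rangle\equiv0\pmod 8$. Let $L_0$ be the sublattice of vectors of even norm; it has index $2$ and contains $u$. The lattice $L_0+\mathbf Z_2\,u/2$ is even, is $g$-stable, and contains $L_0$ with index $2$. It is therefore unimodular, and the first case applies. ∎

The next lemma is classical.

**Lemma 1.5.** *Let $V$ be spanned by a set $\Sigma$ of non-isotropic vectors and let $g\in O(V)$. There is a product $r$ of reflections $s_v$ with $v\in\Sigma$ such that $-1$ is not an eigenvalue of $rg$.*

Suppose that $N=\ker(g+1)\ne0$. Choose $v\in\Sigma$ outside $N^\perp=\mathrm{im}(g+1)$. If $s_vgx=-x$, then $(g+1)x$ is a nonzero multiple of $\langle x,v\rangle v$. This forces $\langle x,v\rangle=0$ and $x\in N$. So $\ker(s_vg+1)\subset N\cap v^\perp\ne N$, and we use induction on $\dim N$. ∎

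## 2. The spinor norm

**2.1.** In this section $K$ is finitely generated over $\mathbf Q$ and is imbedded in $\mathbf C$. Let $\Gamma$ be a profinite group with a homomorphism to $G_K$. Consider a family $(x_\ell)$, indexed by all primes, with $x_\ell\in RO(\Gamma)$ defined over $\mathbf Q_\ell$. We call it *admissible* if there exist a continuous homomorphism $a:\Gamma\to\mathbf Z/2$ and an element $\epsilon\in\mathbf Z/2$ such that
$$\theta(x_\ell)=2^a\chi_\ell^{\,\epsilon}\quad\text{for all }\ell .$$
The admissible families form a group, and they remain admissible under restriction.

We write $[X]$ for the family $([X]_\ell)$. By [D] and Chebotarev's theorem, $w=w(X)$ is independent of $\ell$. Hence, by 1.1(c), $[X]$ is admissible if and only if $\langle2\rangle[X]$ is.

For $Z$ smooth and proper of pure dimension $d$, put $H(Z)=\sum_q(-1)^qH^q(Z_{\bar K},\mathbf Q_\ell)\in R(G_K)$. Poincaré duality gives, for any $j$,

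(a) $\det H(Z)(j)=\chi_\ell^{\,i}$ if $d$ is odd, and $\det H(Z)(j)=(-1)^{w(Z)}\chi_\ell^{\,i}$ if $d$ is even,

where the integer $i$ is independent of $\ell$. In particular $\mathrm{Hyp}(H(Z)(j))$ is admissible when $d$ is odd.

**Lemma 2.2.** *Let $\tilde X$ be the blow-up of $X$ along a smooth closed subscheme $Z$ of pure codimension $c\ge2$. If $c$ is odd, then $[\tilde X]-[X]$ is admissible. If $c$ is even, then $[\tilde X]-[X]-[Z]$ is admissible.*

The cohomology of $\tilde X$ is the orthogonal sum of that of $X$ and of $\bigoplus_{0<i<c}H^{*-2i}(Z)(-i)$. The summands of indices $i,j$ are orthogonal if $i+j<c$. They are paired by minus the cup product of $Z$ if $i+j=c$. Hence
$$[\tilde X]-[X]=\sum_{0<i<c/2}\mathrm{Hyp}\big(H(Z)(m-i)\big)+\langle(-1)^{c/2+1}\rangle[Z],$$
the last term being present only for even $c$. For odd $c$ we apply 2.1(a). For even $c$, the hyperbolic terms contribute $(-1)^{(c/2-1)w(Z)}$ times a power of $\chi_\ell$ to $\theta$. This sign cancels the one given by 1.1(c) for the last term. ∎

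**2.3.** In 2.3–2.6 we assume that $X$ is projective and $n\ge2$. Choose a Lefschetz pencil on $X$ over $K$. Its base locus is smooth of codimension $2$. Blowing it up gives $f:X'\to\mathbf P^1$, each singular fibre of which has a single ordinary double point. We choose the coordinate $x$ on $\mathbf P^1$ so that $X_0=f^{-1}(0)$ is smooth.

Let $U\subset\mathbf A^3_K$ be the variety of binary quadratic forms $Q$ with two distinct zeros, neither of which is a critical value of $f$. The conic $C_Q:y^2=Q$ is a double cover of $\mathbf P^1$. The varieties $Y_Q=X'\times_{\mathbf P^1}C_Q$ form a smooth projective family $Y$ over $U$, with the involution $y\mapsto-y$. Let $\Pi=\pi_1(U)$. Let $M_\ell$ be the anti-invariant part of $H^*(Y_Q,\mathbf Q_\ell)(m)$, regarded as a representation of $\Pi$, with $(-1)^m$ times the cup product form.

**Lemma 2.4.** *$M_\ell$ lies in degree $n$. It is spanned by vectors $v$ with $\langle v,v\rangle=2$ which come from rational Betti cohomology. For each of these vectors, some element of the geometric fundamental group of $U$ acts as $s_v$ on every $M_\ell$.*

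We work over $\mathbf C$. Let $t,t'$ be the zeros of $Q$. We denote by $Y_t,Y_{t'}$ the fibres of $Y_Q$ over them; the involution acts trivially on both. Join $t$ to the critical values of $f$ by simple paths which avoid $t'$ and meet only at $t$.

The variety $Y_Q-Y_{t'}$ is a Lefschetz fibration over an affine line, namely $C_Q$ minus the point over $t'$. So $H_*(Y_Q-Y_{t'},Y_t)$ lies in degree $n$ and has a basis of thimbles, two over each path [La]. The involution interchanges the two thimbles over a path, and their union is an $n$-sphere. By the exact sequence of the pair and the Gysin sequence for $Y_{t'}$, these spheres form a basis of the anti-invariant rational homology of $Y_Q$.

Now let $t$ move along one of the paths towards its critical value $t_0$. Near the critical point, $Y_Q$ has an equation $y^2=\sum z_j^2+t_0-t$, so the corresponding sphere is the vanishing cycle of an ordinary double point. By the Picard–Lefschetz formula its self-intersection is $(-1)^m2$, and a loop of $t$ around $t_0$ acts as the reflection in it. ∎

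Pullback from $X'$ to $Y_Q$ doubles the cup product form. Hence in $RO(\Pi)$ we have

(a) $[Y]=\langle2\rangle[X']+M$, where $M=(M_\ell)$.

**Lemma 2.5.** *$M$ is admissible.*

Write $\theta_\ell=\theta(M_\ell)$. Let $a:\Pi\to\mathbf Z/2$ be the $2$-adic valuation of $\theta_2$. Fix a finite set $\Lambda$ of primes containing $2$. Consider the homomorphisms
$$\psi=(2^{-a}\theta_\ell)_{\ell\in\Lambda},\qquad \chi=(\chi_\ell)_{\ell\in\Lambda}$$
from $\Pi$ to the finite group $\prod_{\ell\in\Lambda}\mathbf Q_\ell^*/\mathbf Q_\ell^{*2}$. Both are trivial on the elements given by 2.4, since these are geometric and have spinor norm $2$. We show that

(a) $\psi(g)\in\{1,\chi(g)\}$ for every $g\in\Pi$.

By 2.4 and 1.5 we may assume that $-1$ is not an eigenvalue of $g$ on $M_2$. This is an open condition. Spread $Y$ and $X'$ out to smooth projective families over a model of $U$ of finite type over $\mathbf Z$. By Chebotarev's theorem [Se2, Ch. 9], we may assume that $g$ is the arithmetic Frobenius at a closed point with residue field $\mathbf F_p$, where $p\notin\Lambda$. Then $\chi_\ell(g)=p$.

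By [D], applied to the fibres of $Y$ and $X'$ at this point, the characteristic polynomial of $g$ on $M_\ell$ has rational coefficients and is independent of $\ell\ne p$. Its complex roots have absolute value $1$. So $r=\det((1+g)/2)$ is a nonzero rational number independent of $\ell$. By 1.1(b), $\theta_\ell(g)=r$ for all $\ell\ne p$. We now examine $r$ at each place other than $p$.

- We have $r>0$, since every root other than $1$ is non-real and occurs together with its conjugate.
- For odd $\ell\ne p$, the anti-invariant part of $H^n(Y_Q,\mathbf Z_\ell(m))/\text{torsion}$ is a unimodular lattice in $M_\ell$. So $r$ has even valuation at $\ell$, by 1.4(a).
- The valuation of $r$ at $2$ is $a(g)$ modulo $2$, by the definition of $a$.

Thus $r$ equals $2^{a(g)}$ or $2^{a(g)}p$ modulo squares, which gives (a).

By (a), $\Pi$ is the union of the two subgroups $\ker\psi$ and $\ker(\psi\chi^{-1})$, so it equals one of them. Hence $\psi=\chi^\epsilon$ for some $\epsilon\in\mathbf Z/2$. One of the two values of $\epsilon$ works for arbitrarily large $\Lambda$, and therefore for all $\ell$. ∎

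**Lemma 2.6.** *$[X']$ is admissible.*

Consider the $K((s))$-point $Q=x^2-s$ of $U$. The same equation defines a regular model of $Y_Q$ over $K[[s]]$. Its special fibre $Y_0$ consists of two copies of $X'$, given by $y=\pm x$, which meet transversally along $X_0$. We claim that in $RO(G_{K((s))})$,

(a) $[Y_Q]=2[X']-\mathrm{Hyp}\big(H(X_0)(m)\big)$.

The sheaves of nearby cycles are $\mathbf Q_\ell$ on $Y_0$ in degree $0$ and $\mathbf Q_\ell(-1)$ on $X_0$ in degree $1$. Hence $H(Y_Q)=2H(X')-H(X_0)-H(X_0)(-1)$. Since $H(X_0)(m-1)$ is dual to $H(X_0)(m)$, the two sides of (a) agree in $R(G_{K((s))})$.

To compare the Witt classes, consider the specialization and restriction maps
$$H^n(Y_Q)\longleftarrow H^n(Y_0)\longrightarrow H^n(X')\oplus H^n(X').$$
They induce the same bilinear form on $H^n(Y_0)$. We check that each image contains its orthogonal.

- The left image is $\ker(T-1)$, where $T$ is the local monodromy [D, 3.6.1]. Its orthogonal is $\mathrm{im}(T-1)$, and $(T-1)^2=0$ because the nearby cycles vanish in degrees $\ge2$.
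- Let $i:X_0\to X'$ be the inclusion. The right image consists of the pairs $(u,v)$ with $i^*u=i^*v$. Its orthogonal consists of the pairs $(i_*z,-i_*z)$. We have $i^*i_*=0$, since $X_0$ has trivial normal bundle.

Both outer spaces are therefore Witt equivalent to the quotient of $H^n(Y_0)$ by its radical. Now (a) follows from 1.3.

Choose a section $G_K\to G_{K((s))}$, using a compatible system of roots of $s$. Restricting (a) and 2.4(a) along it, we get
$$\langle2\rangle[X']=2[X']-\mathrm{Hyp}\big(H(X_0)(m)\big)-M .$$
The first term on the right has trivial spinor norm. The second is admissible since $X_0$ has odd dimension, and the third is admissible by 2.5. So $\langle2\rangle[X']$ is admissible, and so is $[X']$. ∎

**Proposition 2.7.** *For every $X$ as in 0.1 there exists $\epsilon\in\mathbf Z/2$ such that $\theta([X]_\ell)=2^w\chi_\ell^{\,\epsilon}$ for all $\ell$.*

We first show by induction on $n$ that $[X]$ is admissible. For $n=0$ we have a permutation representation, and a transposition has spinor norm $2$. Let $n\ge2$. If $X$ is projective, we use 2.6, 2.2 and the induction hypothesis. In general, by Chow's lemma and Hironaka's theorem, $X$ becomes projective after a sequence of blow-ups with smooth centres, and we use 2.2 again.

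It remains to show that the character $a$ in 2.1 equals $w$. We take $\ell=2$. The hyperbolic terms of $[X]_2$ have unit spinor norms, so $a$ is the valuation of $\theta(H^n_2)$. The lattice $L=H^n(X_{\bar K},\mathbf Z_2(m))/\text{torsion}$ is unimodular. The middle Wu class of the manifold $X(\mathbf C)$ is the reduction modulo $2$ of an integral polynomial in the Chern classes of $X$. That polynomial gives a $G_K$-invariant vector $u\in L$ with $\langle x,x\rangle\equiv\langle x,u\rangle\pmod 2$ for all $x\in L$. Hence $a=w$, by 1.4(b). ∎

## 3. Local fields

**3.1.** In this section $F$ is a finite extension of $k=\mathbf Q_p$, or else $F=k=\mathbf R$. Let $C$ be the completion of $\bar F$. Let $\rho:G_F\to O(V)(k)$ be an orthogonal representation. Write $\theta(V)=\prod_ja_j^{\phi_j}$ with $a_j\in k^*$ and $\phi_j\in H^1(F)$, and put $sp(V)=\sum_j\phi_j\,(a_j)\in H^2(F)$.

The map $\tilde O(V)(C)\to O(V)(C)$ is a surjective local homeomorphism. So $\partial$ in 1.1(d) is defined for continuous cocycles $G_F\to O(V)(C)$, and it is the same for cohomologous cocycles. We may regard $\rho$ as such a cocycle. Choosing lifts of the $\rho(g)$ and using 1.1(a), we obtain Fröhlich's formula

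(a) $\partial\rho=sw_2(V)+sp(V)$.

Let $k=\mathbf Q_p$ and $P=\mathrm{Hyp}(\mathbf Q_p(1))$. Then

(b) $sw_2(P)=c_p$ and $sp(P)=c_p+c_2$.

It suffices to check this for $F=\mathbf Q_p$, where $H^2(F)=\mathbf Z/2$. Regarded as a character of $\mathbf Q_p^*$, $\chi_p$ is nontrivial on $-1$, so it has no square root. This gives the first formula. We have $\theta(P)=\chi_p$. If $p$ is odd, then $sp(P)=(\pm p)(u)\ne0$, where $u$ is a non-square unit, while $c_2=0$. If $p=2$, then $sp(P)=(-1)(-1)+(2)(5)=0$. This gives the second formula.

In 3.2–3.5 we assume that $k=\mathbf Q_p$. For an orthogonal Hodge–Tate representation $V$ put
$$D^i=(V\otimes C(i))^{G_F},\qquad D=\bigoplus_iD^i,\qquad h=\sum_{i>0}i\dim D^i .$$
Then $D$ is a quadratic space over $F$, in which $D^i$ is dual to $D^{-i}$. Let $\mu:\mathbf G_m\to SO(D)$ be the grading. The pullback of $\mathrm{Spin}(D)$ along $\mu$ is $h$ times the Kummer extension.

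**Lemma 3.2.** *We have $hw(D)=hw(V)\,sw(V)\,(1+sp(V)+hc_2)$.*

After replacing $\mu$ by $\mu^{-1}$ if necessary, the Hodge–Tate decomposition is an isometry $x:V\otimes C\to D\otimes_FC$ such that
$$x\,\rho(g)\,g(x)^{-1}=\mu(\chi_p(g))\qquad(g\in G_F).$$
Choose an isometry $y:V\otimes\bar F\to D\otimes_F\bar F$. Then $D$ is the twist of $V$ by the cocycle $c(g)=y^{-1}g(y)$. With $z=y^{-1}x\in O(V)(C)$ we have
$$z\,\rho(g)\,g(z)^{-1}=\big(y^{-1}\mu(\chi_p(g))\,y\big)\,c(g).$$
Hence $\det c=\det\rho$. Now lift the two factors on the right separately. The twist of $\mathrm{Spin}(V)$ by $c$ is $\mathrm{Spin}(D)$, so we get $\partial\rho=\partial c+h\xi$. Here $\xi\in H^2(F)$ is the Kummer obstruction of the cocycle $\chi_p:G_F\to C^*$.

For $V=P$ we have $h=1$ and we can take $c=1$. So 3.1(a),(b) give $\xi=c_2$. In general, then, $\partial c=sw_2(V)+sp(V)+hc_2$, and we apply 1.1(d). ∎

If $V$ is de Rham, let $WD(V)$ be the representation of the Weil group $W_F$ on $D_{pst}(V)$, with coefficients extended to $\bar{\mathbf Q}_p$. We disregard the monodromy operator. This representation is orthogonal. We identify $H^2(W_F,\mathbf Z/2)$ with $H^2(F)$.

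**Lemma 3.3.** *If $V$ is de Rham, then $sw_2(V)=sw_2(WD(V))+hc_p$.*

The formula holds for $P$, by 3.1(b), since $WD(P)$ is unramified. Adding $P$ to $V$ if necessary, we may assume that $h$ is even. Then $\mu$ lifts to the spin group.

We use Wintenberger's theorem ([W1], [W2]): *if the Hodge–Tate cocharacter of a potentially semistable representation lifts through a central isogeny, then the representation restricted to some open subgroup has a semistable lift.* Thus $\rho$ has a semistable lift to $\mathrm{Spin}(V)(\mathbf Q_p)$ on an open subgroup $G'$ of $G_F$.

Let $\tilde G$ be the pullback of $\tilde O(V)(\bar{\mathbf Q}_p)$ along $\rho$, and let $\tilde W\subset\tilde G$ be the preimage of $W_F$. The lift identifies $G'$ with an open subgroup of $\tilde G$. Any algebraic representation $S$ of $\tilde O(V)$ is a representation of $\tilde G$ which is semistable on $G'$. So $D_{pst}(S)$ is defined, using the open subgroups of $G'$, and it has a semilinear action of $\tilde G$. The usual linearization by Frobenius turns it into a representation of $\tilde W$.

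This construction is an exact tensor functor of $S$. It therefore comes from a homomorphism $\tilde W\to\tilde O(V)(\bar{\mathbf Q}_p)$. This homomorphism lifts $WD(V)$ and is the identity on the central subgroup $\{\pm1\}$. So $\tilde W$ is also the pullback of $\tilde O(V)$ along $WD(V)$, which is the required equality. ∎

**Lemma 3.4.** *Let $X$ be as in 0.1, over $F$. The virtual quadratic space underlying $[X]_p$ has Hasse–Witt class $1+\eta c_2$. Moreover $h([X]_p)\equiv\eta\pmod2$.*

Descend $X$ to a subfield of $\mathbf C$. The space in question is obtained by extension of scalars from the analogous Betti space over $\mathbf Q$. A unimodular $\mathbf Z$-lattice becomes a sum of copies of $\langle1\rangle$ and $\langle-1\rangle$ over $\mathbf Q$. So the Betti space is $N^+\langle1\rangle+N^-\langle-1\rangle$. The formulas for the Euler characteristic and the signature give
$$N^++N^-=\sum_q(-1)^qe_q,\qquad N^+-N^-=(-1)^m\sum_qe_q .$$
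By Serre duality $e_q=e_{n-q}$. Hence
$$N^-=2\sum_{q<m,\ m-q\text{ odd}}(-1)^qe_q\equiv2\eta\pmod4,$$
and the Hasse–Witt class is $(1+(-1))^{N^-}=1+\eta c_2$. For the last assertion, $D^i$ has virtual dimension $\pm e_{m-i}$. ∎

**Proposition 3.5.** *Let $X$ be as in 0.1, over $F$. Assume that $\theta([X]_p)=2^w\chi_p^{\,\epsilon}$. Then $\delta_\ell(X)=(\epsilon+\eta)(c_p+c_2)$ for every $\ell$.*

The de Rham comparison isomorphism [Fa] respects cup products and traces. The Hodge filtration is self-dual, so $H^n_{dR}$ is isometric to its graded space. Thus the space $D$ attached to $[X]_p$ is $[X]_{dR}$. By the assumption and 3.1(b), we have $sp([X]_p)=(2)w+\epsilon(c_p+c_2)$.

Both sides of 3.2 are multiplicative, so 3.2 applies to $[X]_p$. Together with 3.4 it gives
$$hw([X]_{dR})=sw([X]_p)\,\big(1+(2)w+\epsilon(c_p+c_2)\big).$$
So $hw_1([X]_{dR})=w$, and the proposition holds for $\ell=p$.

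Now let $\ell\ne p$. By Ochiai's theorem [O], the virtual representations $\sum_q(-1)^qH^q(X_{\bar F},\mathbf Q_\ell)$ and $\sum_q(-1)^qWD(H^q(X_{\bar F},\mathbf Q_p))$ of $W_F$ have the same rational valued character. Their irreducible constituents are smooth, so they can be compared through a field isomorphism $\bar{\mathbf Q}_\ell\cong\bar{\mathbf Q}_p$. By 1.3, 3.3 and 3.4,
$$sw_2([X]_\ell)=sw_2(WD([X]_p))=sw_2([X]_p)+\eta c_p .$$
Since $c_\ell=0$ over $F$, this says that $\delta_\ell(X)=\delta_p(X)$. ∎

## 4. The Hasse principle

**4.1.** We prove Theorem 0.3. We may assume that $K$ is finitely generated. We must show that $\epsilon=\eta$ modulo $2$ in 2.7.

Assume first that $K$ is a number field. Let $v$ be a place of $K$ with $K_v=\mathbf Q_p$ and $p$ odd. By 3.5, the class $\delta_\ell(X)\in\mathrm{Br}(K)$ has local invariant $(\epsilon+\eta)/2$ at $v$. There are infinitely many such $v$, and a Brauer class has only finitely many nonzero invariants. Hence $\epsilon=\eta$ modulo $2$.

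In general, spread $X$ out to a smooth proper family over a smooth connected $\mathbf Q$-variety $S$ with function field $K$. The characters in 2.7 factor through the quotient $\pi_1(S)$ of $G_K$. So the identity in 2.7 holds, with the same $\epsilon$, for the fibre over a closed point of $S$. This fibre is defined over a number field and has the same $\eta$ as $X$. The previous case applies. ∎

**4.2.** We prove Theorem 0.2. For $p$-adic $K$ it follows from 0.3 and 3.5.

Let $K=\mathbf R$. Let $V$ be the virtual orthogonal representation of $G_{\mathbf R}$ over $\mathbf Q$ formed from the groups $H^q(X(\mathbf C),\mathbf Q(m))$ as in 0.1. Then $V\otimes\mathbf Q_\ell=[X]_\ell$, and $[X]_{dR}$ is the twist of $V\otimes\mathbf R$ by this representation.

The spinor norm of complex conjugation on $V$ lies in $\mathbf Q^*/\mathbf Q^{*2}$. By 0.3 it equals $2^w(-1)^\eta$ in every $\mathbf Q_\ell$, hence also in $\mathbf Q$. So $sp(V\otimes\mathbf R)=\eta c_2$. The proof of 3.4 gives $hw(V)=1+\eta c_2$. By 1.1(d) and 3.1(a), we get $hw([X]_{dR})=sw([X]_\ell)$. Over $\mathbf R$ we have $(2)=0$ and $c_\ell=c_2$, so $\delta_\ell(X)=0$.

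Finally let $K$ be a number field. The formation of $\delta_\ell(X)$ commutes with extension of $K$, so this class vanishes at every place. By the Hasse principle for $\mathrm{Br}(K)$ it is zero. ∎

## 5. An example: complete intersections

**5.1.** Let $S$ be a nonempty open subset of $\mathbf A^N_{\mathbf Q}$, and let $\mathcal X\to S$ be smooth and proper of even relative dimension. Stiefel–Whitney and Hasse–Witt classes are defined over $S$ and commute with base change [EKV]. So there is a class $\delta\in\mathrm{Br}(S)$ whose value at any field valued point is $\delta_\ell$ of the fibre. By 0.2, $\delta$ vanishes on $S(\mathbf Q_p)$ for every $p$.

By Harari's theorem [H, 2.1.1], a class in $\mathrm{Br}(S)$ which does not extend to $\mathbf A^N_{\mathbf Q}$ takes a nonzero value on $S(\mathbf Q_p)$ for infinitely many $p$. Hence $\delta$ comes from $\mathrm{Br}(\mathbf A^N_{\mathbf Q})=\mathrm{Br}(\mathbf Q)$. Evaluating at a rational point and using 0.2, we see that $\delta=0$. Taking for $S$ the space of equations of smooth complete intersections of a given multidegree, we obtain:

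**Corollary 5.2.** *Let $K$ be any field of characteristic $0$, and let $X$ be a smooth complete intersection of even dimension in a projective space over $K$. Then $\delta_\ell(X)=0$ for every $\ell$.*
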